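\documentclass[11pt]{article}
\usepackage{times,fullpage,amsmath,amsthm,amssymb,hyperref}

\title{An $O(m\log\log n)$-Time Algorithm for\\ Shortest Paths in Undirected Graphs with Real Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\lo}{\operatorname{lo}}
\newcommand{\hi}{\operatorname{hi}}
\newcommand{\mass}{\operatorname{mass}}
\newcommand{\Advance}{\textsc{Advance}}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm for single-source shortest paths in a connected undirected graph with $n$ vertices, $m$ edges, and arbitrary nonnegative real weights. It runs in $O(m\log\log n)$ time, and it only adds and compares weights. On sparse graphs, the previous bounds exceed linear by a factor of about $\sqrt{\log n}$. The algorithm has two parts. We (i)~show that an edge weight can either be located in a global list of magnitudes by a short search, or belongs to a small subgraph whose magnitude need not be known, and (ii)~run a hierarchical version of Dijkstra's algorithm on a directed graph in which each such subgraph appears twice.
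\end{abstract}

\section{Introduction}

Let $G$ be a connected undirected graph with $n$ vertices, $m$ edges, and nonnegative real edge weights, and let $s$ be a vertex. The \emph{single-source shortest path} problem asks for the distance from $s$ to every vertex. The standard model for real weights is the \emph{comparison-addition} model, in which weights may be added and compared, but their digits cannot be read.

Our starting point is a closing remark of Chan, Cheng, and Zheng~\cite{CCZ}. They obtained an optimal algorithm for higher-order Voronoi diagrams by converting a verification algorithm into a construction algorithm. They noted that the conversion costs too much to help with near-linear problems such as minimum spanning trees. Shortest paths are a particularly stark case. A proposed shortest-path tree can be verified in linear time by a few lines of code, yet the known construction algorithms are much slower.

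Table~\ref{tbl} summarizes the history. Dijkstra's algorithm~\cite{Dijkstra} takes $O(m+n\log n)$ time with Fibonacci heaps~\cite{FT}, and is optimal if the vertices must also be listed by distance (see~\cite{HHRTT}). For integer weights on a word RAM, Thorup~\cite{Thorup} avoided sorting and reached linear time. Pettie and Ramachandran~\cite{PR} carried his approach over to real weights. Their bound depends on the ratio $r$ of the largest weight to the smallest, and is $O(m\alpha(m,n)+n\log n)$ in general. They also showed that the $n\log n$ term is unavoidable for a natural class of algorithms of Thorup's type. Duan, Mao, Shu, and Yin~\cite{DMSY23} were the first to beat $n\log n$ on all sparse undirected graphs, by a different method, and directed graphs followed~\cite{DMMSY25,DMSY26}. All bounds known to us for unrestricted real weights are at least $n\sqrt{\log n}$.

\begin{table}[t]
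\centering
\begin{tabular}{|ll|ll|}\hline
authors & & run time & \\\hline
Dijkstra '59 & \cite{Dijkstra} & $O(n^2)$ & det.$^*$\\
Fredman and Tarjan '87 & \cite{FT} & $O(m+n\log n)$ & det.$^*$\\
Pettie and Ramachandran '05 & \cite{PR} & $O(m\alpha(m,n)+n\min\{\log n,\log\log r\})$ & det.\\
Duan, Mao, Shu, and Yin '23 & \cite{DMSY23} & $O(m\sqrt{\log n\log\log n})$ & rand.\\
Duan, Mao, Mao, Shu, and Yin '25 & \cite{DMMSY25} & $O(m\log^{2/3}n)$ & det.$^*$\\
Duan, Mao, Shu, and Yin '26 & \cite{DMSY26} & $O(m\sqrt{\log n}+\sqrt{mn\log n\log\log n})$ & det.$^*$\\
new & & $O(m\log\log n)$ & det.\\\hline
\end{tabular}
\caption{Selected algorithms for real-weighted single-source shortest paths. Those marked $^*$ also apply to directed graphs.}\label{tbl}
\end{table}

\paragraph{New result.}
We solve the undirected problem deterministically in $O(m\log\log n)$ time in the comparison-addition model, with no assumption on the weights. For sparse graphs, this reduces the gap between construction and verification exponentially, from about $\sqrt{\log n}$ to $\log\log n$.

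\paragraph{Technical challenges and overview.}
If every edge entering a vertex set weighs at least $\rho$, then Dijkstra's algorithm can run inside the set up to $\rho$ time units ahead of the rest of the graph. This observation goes back to Dinitz~\cite{Dinitz}. Thorup applies it to the connected components formed by the edges lighter than each power of two. To build these components from real weights, one must essentially sort the edges of a minimum spanning tree by order of magnitude. That takes $\Omega(n\log n)$ comparisons even for a star.

In a star, of course, the order of the edges is irrelevant. We show that this is the only kind of difficulty. We maintain a sorted list of magnitudes, and pay for a full binary search only $O(m/\log n)$ times. Most other weights are inserted by an $O(\log\log n)$-time finger search, starting from a related edge whose weight differs by a factor of at most $2^{O(\log^2 n)}$. When no such edge is available, we find a small subgraph that we call a \emph{satellite}. The edges leaving a satellite are of two kinds. Its own edges lead to vertices that are, on the scale of the satellite, all very close to each other. The remaining edges are heavier than its own. No shortest path can both enter and leave a satellite along its own edges, since going directly is shorter.

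We never determine the magnitude of a satellite. Instead we pretend that it is as heavy as the lightest of those remaining edges, and make two copies of it. One copy serves the paths that descend toward lighter parts of the graph, and the other serves the paths that come back up. The copies can be processed in a topological order, which takes the place of the sorted order. This is how we escape the lower bound of~\cite{PR}.

The copies turn $G$ into a directed graph, so existing undirected algorithms cannot be used as a black box. We give a complete algorithm for the resulting problem in Section~\ref{sec:guided}. It follows Thorup~\cite{Thorup} and Pettie and Ramachandran~\cite{PR}, from whom we take the hierarchy, the accounting by spanning-tree mass, and the grouping of children along a spanning tree. Topologically ordered children appear in Hagerup's algorithm for directed graphs with integer weights~\cite{Hagerup}. Growing clusters to a size limit is an idea of Fredman and Tarjan~\cite{FT}, and the two copies resemble the upward and downward searches in contraction hierarchies~\cite{GSSD}. To our knowledge, the decomposition into satellites is new. We do not use the decision-tree technique of~\cite{CCZ}.

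\paragraph{Applications.}
We mention two immediate consequences.
\begin{itemize}
\item The \emph{network Voronoi diagram} of a set of sites in $G$ assigns each vertex to a nearest site. It is obtained by merging the sites into one source, and so can be computed in $O(m\log\log n)$ time.
\item Mehlhorn's 2-approximation algorithm for Steiner trees~\cite{Mehlhorn} needs one such diagram and minimum spanning tree computations, and so also runs in $O(m\log\log n)$ time.
\end{itemize}

\section{Preliminaries}

We write $w(e)$ for the weight of an edge $e$. After contracting edges of weight zero and keeping the lightest of any parallel edges, we may assume that $G$ is simple and that all weights are positive. We also assume that $n$ exceeds a suitable constant. Ties are broken by edge index whenever we speak of a lightest or heaviest edge. Throughout, $k$ is the smallest power of two with $k\ge\log_2 n$.

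Data other than weights are stored in $O(\log n)$-bit words on a RAM. We use subtraction freely, since a difference $a-b$ can be stored as the pair $(a,b)$. Every real number we compute is an integer combination of the values $w(e)/16$. Multiplying all weights by 16 preserves shortest paths, so we may assume that these values are available. Multiplying a number by $k$ takes $O(\log\log n)$ additions.

A minimum spanning tree can be computed in $O(m\log\log n)$ time~\cite{Yao}. We also use union-find~\cite{Tarjan}, constant-time lowest common ancestor queries~\cite{HT}, and the following deterministic data structures.

\begin{lemma}\label{lem:tools}
\leavevmode
\begin{enumerate}
\item[(a)] \emph{Heaps}~\cite{FT}. Insertion, melding, finding the minimum, and decreasing a key take $O(1)$ amortized time. Deletion from a heap of size $h$ takes $O(1+\log h)$ amortized time.
\item[(b)] \emph{Finger search}~\cite{HM}. A sorted list can be maintained so that a search starting $d$ positions from its target takes $O(\log(d+2))$ time, and insertion at a known position takes $O(1)$ amortized time.
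\item[(c)] \emph{Integer sets}~\cite{vEB}. After $O(N)$ initialization, a subset of $\{1,\ldots,N\}$ supports insertion, deletion, minimum, and predecessor queries in $O(\log\log N)$ time.
\item[(d)] \emph{Split-findmin}~\cite{Gabow} (see also~\cite{Pettie}). Start with a sequence of $N$ keys equal to $\infty$. Any $M\ge N$ operations that split a sequence in two, decrease a key, or report the minimum of a sequence take $O(M\alpha(M,N))$ time in total.
\end{enumerate}
\end{lemma}

The two halves of our algorithm communicate through the following structure.

\begin{definition}\label{def:guide}
Let $D$ be a directed graph with nonnegative arc weights. A \emph{guide} for $D$ consists of a rooted tree with ordered children, and an undirected tree $S$ on the vertices of $D$, called the \emph{skeleton}. They satisfy the following conditions.
\begin{enumerate}
\item[(G1)] The leaves of the rooted tree are sets of at most $k$ vertices that partition the vertex set. Each internal node is the union of its two or more children, and its internal children precede its leaf children. Every node induces a connected subtree of $S$.
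\item[(G2)] Each internal node $C$ has a \emph{scale} $\sigma(C)>0$, and its internal children have scale at most $\sigma(C)/2$.
\item[(G3)] If an arc goes from a child $X$ of $C$ to a different child $Y$ of $C$, then either its weight is at least $\sigma(C)$, or $Y$ is a leaf and $X$ precedes $Y$.
\item[(G4)] If $uv$ is an edge of $S$ and $C$ is the lowest internal node containing $u$ and $v$, then $\dist_D(u,v)$ and $\dist_D(v,u)$ are both at most $20\sigma(C)$.
\end{enumerate}
\end{definition}

Section~\ref{sec:reduce} reduces our problem to shortest paths in a directed graph that comes with a guide. Section~\ref{sec:guided} solves that problem.

\section{Reduction to the Guided Problem}\label{sec:reduce}

We begin with the decomposition. Given a partition of the vertices into \emph{pieces}, call an edge \emph{crossing} if its ends lie in different pieces.

\begin{lemma}\label{lem:decomp}
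In $O(m\log\log n)$ time, we can delete some edges that lie on no shortest path, and compute the following for the remaining graph:
\begin{itemize}
\item positive numbers $\rho_1,\ldots,\rho_t$ with $\rho_{i+1}\ge2\rho_i$;
\item a partition into pieces of at most $k$ vertices, each with a spanning tree. Some pieces are called \emph{satellites}, and the satellites are linearly ordered;
\item a \emph{level} $\ell(e)\in\{1,\ldots,t\}$ for each crossing edge $e$. Some crossing edges are called \emph{raised}. A raised edge has an \emph{owner}, which is a satellite containing one of its ends.
\end{itemize}
Let $\ell(P)$ be the smallest level of a crossing edge incident to the piece $P$. Then:
\begin{enumerate}
\item[(P1)] Every crossing edge has $w(e)\le4\rho_{\ell(e)}$. If it is not raised, then also $w(e)\ge\rho_{\ell(e)}$.
\item[(P2)] Every edge of the spanning tree of $P$ weighs at most $4\rho_{\ell(P)}$.
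\item[(P3)] A raised edge with owner $Q$ has level $\ell(Q)$. If its other end lies in a satellite, that satellite comes after $Q$ in the order.
\item[(P4)] No shortest path enters a satellite $Q$ by an edge owned by $Q$ and next leaves $Q$ by an edge owned by $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Compute the minimum spanning tree $T$. Distances in $T$ are available in constant time from depths and lowest common ancestors. Delete each edge $uv$ with $w(uv)>\dist_T(u,v)$. The \emph{volume} of a vertex set is the sum of its degrees in the remaining graph.

\paragraph{Units and basins.}
For a proper subset $A$ of the vertices, let $e(A)$ be the lightest edge leaving $A$. This edge is in $T$. Start with singleton sets. While two sets $A,B$ have $e(A)=e(B)$ and total volume less than $k$, merge them along that edge. Call the final sets \emph{units}. A unit is a single vertex or has volume less than $k$. By induction on the merges, a unit $U$ is spanned by edges of $T$ that are all lighter than $e(U)$. Put $\lambda(U)=w(e(U))$, and write $\lambda(v)=\lambda(U)$ for $v\in U$.

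Let each unit $U$ point to the unit $U'$ at the other end of $e(U)$. Either $e(U')$ is lighter than $e(U)$, or the two edges coincide, in which case $U,U'$ form a \emph{mutual pair}. Hence each connected component of the pointer graph contains exactly one mutual pair. Call the union of the units in a component a \emph{basin}. A mutual pair was not merged, so it has volume at least $k$. There are therefore at most $2m/k$ basins.

Each basin is a subtree of $T$. The fewer than $2m/k$ edges of $T$ that join different basins are called \emph{connectors}. In each basin, choose an end of the edge $e(U)$ shared by the mutual pair as the \emph{root}. Let $r(v)$ be the root of the basin of $v$. For a vertex $v$ and an edge $e=uv$ between different units, define
\[
\mu(v)=\dist_T(v,r(v)),\qquad H(e)=\dist_T(r(u),r(v)).
\]
If $H(e)>0$, let $f(e)$ be the heaviest connector on the path in $T$ from $r(u)$ to $r(v)$.

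Call $e$ \emph{long} if $3H(e)\ge w(e)$. If $e$ is not long, we say that it \emph{belongs} to whichever of its two end units $U$ has the heavier edge $e(U)$; for the two units of a mutual pair, choose either. In particular, $e(U)$ belongs to $U$ whenever $U$ is not in a mutual pair.

\begin{observation}\label{obs:ratios}
Let $e$ be an edge between different units.
\begin{enumerate}
\item[(a)] For every vertex $v$, we have $\mu(v)\le n\lambda(v)$.
\item[(b)] If $H(e)>0$, then $H(e)/n\le w(f(e))\le w(e)$.
\item[(c)] If $e$ belongs to $U$, then $\lambda(U)\le w(e)\le3n\lambda(U)$.
\end{enumerate}
\end{observation}
\begin{proof}
The values of $\lambda$ do not increase along pointers. So every edge on the path in $T$ from $v$ to $r(v)$ weighs at most $\lambda(v)$, which gives (a).

For (b), let $e=uv$ and consider the path in $T$ from $r(u)$ to $r(v)$. Any edge of it that is not a connector lies on the path from $x$ to $r(x)$, for an end $x$ of some connector on it. Such an edge weighs at most $\lambda(x)$, which is at most the weight of that connector. Thus $f(e)$ has maximum weight on the path, and $w(f(e))\ge H(e)/n$. The path is also covered by the paths in $T$ from $r(u)$ to $u$, from $u$ to $v$, and from $v$ to $r(v)$. Their edges weigh at most $\lambda(u)$, $w(e)$, and $\lambda(v)$ respectively, and $\lambda(u),\lambda(v)\le w(e)$.

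For (c), the edge $e=uv$ was not deleted, so $w(e)\le\mu(u)+H(e)+\mu(v)$. Since $H(e)<w(e)/3$, part (a) gives $w(e)\le\frac32(\mu(u)+\mu(v))\le3n\lambda(U)$. The lower bound holds because $e$ leaves $U$.
\end{proof}

\paragraph{The grid.}
We maintain a sorted list of numbers, called the \emph{grid}, in which consecutive entries differ by a factor of at least 2. To \emph{place} an edge $e$, we search for $w(e)$. If an entry $g$ satisfies $g/2<w(e)<2g$, we assign $e$ to one such entry. Otherwise we insert $w(e)$ and assign $e$ to it.

A search from scratch takes $O(\log n)$ time. If we know a placed edge whose weight is within a factor $2^{O(\log^2n)}$ of $w(e)$, then its entry is $O(\log^2n)$ positions away, and a finger search takes $O(\log\log n)$ time.

First place all connectors, and the heaviest edge of the graph, from scratch. Then place every long edge $e$ by a finger search from $f(e)$. By Observation~\ref{obs:ratios}(b), their weights are within a factor $3n$.

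\paragraph{Growing the satellites.}
We partition the units into \emph{classes}. Initially each mutual pair is a class, and every other unit is a class by itself. An edge belongs to a class if it belongs to one of its units. Thus $e(U)$ always belongs to the class of $U$. Let $\lo(Q)$ and $\hi(Q)$ be the smallest and largest weights of the edges belonging to a class $Q$. Every edge leaving a unit of $Q$ weighs at least $\lo(Q)$.

To \emph{anchor} a class is to place all the edges that belong to it. An anchored class never changes again. Whenever a class has volume at least $k$, we anchor it, by placing one of its edges from scratch and the others by finger searches from that edge. In particular, all mutual pairs are anchored at the start.

Put $R=4k$. An unanchored class $Q$ is \emph{closed} if it satisfies three conditions:
\begin{enumerate}
\item[(C1)] Every edge $e$ that leaves $Q$ and does not belong to $Q$ has $w(e)>\hi(Q)$.
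\item[(C2)] Every edge $e$ that belongs to $Q$ and has an end $v\notin Q$ has $R\mu(v)<\lo(Q)$.
\item[(C3)] Every edge $e$ that belongs to $Q$ has $RH(e)<\lo(Q)$.
\end{enumerate}
Suppose that an edge $e$ violates one of these conditions. Define an edge $f$ as follows: $f=e$ for (C1); $f=e(U)$ for (C2), where $U$ is the unit of $v$; and $f=f(e)$ for (C3). In every case,
\begin{equation}\label{eq:near}
\frac{\lo(Q)}{nR}\ \le\ w(f)\ \le\ \hi(Q).
\end{equation}
For (C1) this is immediate. For (C2) it follows from $\mu(v)/n\le\lambda(v)\le w(e)$, and for (C3) from Observation~\ref{obs:ratios}(b).

If $f$ has been placed, anchor $Q$ by finger searches from $f$. This always applies to (C3). Otherwise $f$ is not long, and it belongs to an unanchored class $Q'\ne Q$ that contains the other end of $e$. In this case, merge $Q$ and $Q'$, whether or not $Q'$ is closed. The edge $e$ joins the two parts and belongs to the merged class. Repeat until every class is anchored or closed.

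The satellites are the closed classes. The other pieces are the individual units of the anchored classes. Each piece is a single vertex or has volume less than $k$. The spanning tree of a satellite consists of the spanning trees of its units and the edges along which its classes were merged.

\paragraph{Assigning levels.}
Let $g_1<\cdots<g_t$ be the final grid, and put $\rho_i=g_i/2$. A crossing edge is raised if it belongs to a satellite, which is then its owner. Every other crossing edge is long or belongs to an anchored class, and so has been placed. Its level is the index of its grid entry, which gives (P1) for that edge.

Suppose that an edge owned by $Q'$ ends in another satellite $Q$. By (C1), its weight exceeds $\hi(Q)$, so $\hi(Q')>\hi(Q)$. These relations are therefore acyclic, and we order the satellites topologically, with $Q'$ before $Q$. Process the satellites in this order. When we reach $Q$, all crossing edges at $Q$ that it does not own already have levels. Let $\ell$ be the smallest of these levels, or $t$ if there are none. Give level $\ell$ to all edges owned by $Q$. Then $\ell(Q)=\ell$, and (P3) holds.

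We claim that $\hi(Q)\le4\rho_{\ell(Q)}$. If $\ell(Q)$ is the level of an edge $e$ not owned by $Q$, then $\hi(Q)<w(e)\le4\rho_{\ell(e)}$, by (C1) and by (P1) for the edges handled earlier. Otherwise $\ell(Q)=t$, and the claim holds because the heaviest edge of the graph was placed. The claim gives (P1) for the edges owned by $Q$. It also gives (P2) for $Q$, whose spanning tree has no edge of weight above $\hi(Q)$. For a piece that is a unit $U$, property (P2) follows from (P1), since each edge of its spanning tree is lighter than every edge leaving $U$.

For (P4), suppose that a path goes from $a\notin Q$ through $Q$ to $b\notin Q$, entering and leaving by edges owned by $Q$. Its length is at least $\lo(Q)$. Fewer than $k$ edges belong to $Q$, and they connect the units of $Q$ to each other and to $a$ and $b$. All vertices of a unit have the same root. So (C3) and the triangle inequality give $\dist_T(r(a),r(b))\le k\lo(Q)/R$. Together with (C2), this yields
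\[
\dist_T(a,b)\ \le\ \mu(a)+\dist_T(r(a),r(b))+\mu(b)\ \le\ \frac{k+2}{R}\lo(Q)\ <\ \lo(Q).
\]
Hence the path is not shortest.

\paragraph{Running time analysis.}
To form the units, keep a heap of the incident edges for each set of volume less than $k$. On a merge, meld the heaps, relabel the vertices of the smaller set, and discard internal edges from the top of the heap. Only the new set can create a new pair to merge. This takes $O(m\log k)$ time. To find the edges $f(e)$, sort the connectors and build the binary tree recording how they merge the basins in that order. Then $f(e)$ is given by a lowest common ancestor query.

Each unanchored class keeps $\lo$, $\hi$, the edge belonging to it with largest $H$, and two heaps of size $O(k)$. One heap holds the candidates for violating (C1), keyed by weight. The other holds the candidates for violating (C2), keyed by $\mu(v)$. Entries with both ends in the class are discarded when they reach the top. We test each class when it is created; the conditions depend only on the class itself, so it need not be tested again. There are $O(n)$ tests and $O(m)$ discarded entries, each costing $O(\log k)$ time.

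It remains to bound the searches. Classes anchored because of their volume are disjoint, so there are $O(m/k)$ searches from scratch. They take $O(m)$ time in total. For the finger searches, we claim that a class $Q$ with $j$ units satisfies
\[
\hi(Q)/\lo(Q)\ \le\ (3n^2R)^j/(nR).
\]
For the initial classes, this follows from Observation~\ref{obs:ratios}(c). By~\eqref{eq:near}, the ratio for a merged class is at most $nR$ times the product of the ratios of its two parts, so the claim follows by induction. A class has at most $2k$ units when it is anchored. Thus, by~\eqref{eq:near} again, every finger search spans a factor of $2^{O(\log^2n)}$ and takes $O(\log\log n)$ time.
\end{proof}

We now use property (P4) to split each satellite in two.

\begin{theorem}\label{thm:reduce}
In $O(m\log\log n)$ time, we can construct a directed graph $D$ with at most $2n$ vertices and $O(m)$ arcs, together with a guide and a source. The distances from $s$ in $G$ can be recovered in $O(m)$ time from a shortest-path tree of $D$.
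\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:decomp}. Each vertex $v$ in a satellite gets two copies, $v^-$ and $v^+$. For any other vertex, put $v^-=v^+=v$. The source is $s^-$. The arcs are as follows, and those of the first three types inherit the weight of their edge.
\begin{enumerate}
\item An edge $uv$ inside a piece gives arcs in both directions between $u^-$ and $v^-$, and between $u^+$ and $v^+$.
\item A crossing edge $uv$ that is not raised gives $u^+\to v^-$ and $v^+\to u^-$.
\item A raised edge $uv$, with $u$ in its owner, gives $u^-\to v^-$ and $v^+\to u^+$.
\item A vertex $v$ in a satellite $Q$ gives $v^-\to v^+$ of weight $0$, and $v^+\to v^-$ of weight $\rho_{\ell(Q)}$.
\end{enumerate}

\paragraph{Distances are preserved.}
Every path from $s^-$ to $v^+$ projects to a walk in $G$ that is no longer. Conversely, take a shortest path from $s$ to $v$ in $G$, and replace each crossing edge by its arc in the direction of travel. That arc enters a satellite at a $-$ copy unless the satellite owns the edge. It leaves a satellite from a $+$ copy unless the satellite owns the edge. By (P4), no visit to a satellite begins at a $+$ copy and ends at a $-$ copy. So the arcs can be joined, using arcs of type~1 and arcs of weight zero, into a path from $s^-$ to $v^+$ of the same length.

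Next we reweight, as in Johnson's algorithm~\cite{Johnson}. Put $\varphi(v^-)=\rho_{\ell(Q)}/2$ for $v$ in a satellite $Q$, and $\varphi=0$ at all other vertices. Add $\varphi(x)-\varphi(y)$ to the weight of each arc $x\to y$, and call the result $D$. Shortest paths are unchanged, and we check below that no weight becomes negative. Summing the original weights down a shortest-path tree of $D$ gives $\dist_G(s,v)$ at $v^+$.

\paragraph{Building the guide.}
The leaves are the pieces that are not satellites, and the two copies $Q^-,Q^+$ of each satellite $Q$. The skeleton has three kinds of edges:
\begin{itemize}
\item in each leaf, a copy of the spanning tree of its piece;
\item for each satellite $Q$, one edge $v^-v^+$ with $v\in Q$, which we give level $\ell(Q)$;
\item an edge $u^+v^+$ of level $\ell(uv)$ for each crossing edge $uv$ in a spanning tree of the pieces that is minimum with respect to levels.
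\end{itemize}
For each $\ell$, join the leaves by the skeleton edges of level at most $\ell$. The components with two or more leaves, over all $\ell$, are the internal nodes. The level of such a node $C$ is the first $\ell$ at which it appears, and its scale is $\sigma(C)=\rho_\ell/4$. Order its children as follows: first the internal nodes, then the leaves that are not copies of satellites, then the leaves $Q^-$ in the order of the satellites, and finally the leaves $Q^+$ in the reverse order. Counting sort and union-find build all of this within the time bound.

Conditions (G1) and (G2) are immediate. The construction also has two further properties. The parent of a leaf made from a piece $P$ has level $\ell(P)$. And all copies of the ends of a crossing edge $e$ lie in a common node of level at most $\ell(e)$.

\paragraph{Checking the guide.}
Arcs of type~1 stay within a leaf and keep their weights. We verify (G3) for the other types; this also shows that their weights are nonnegative. Let $C$ be the lowest node containing both ends of the arc.

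An arc of type~2 comes from an edge $e$ with $w(e)\ge\rho_{\ell(e)}$, and its head has $\varphi\le\rho_{\ell(e)}/2$. Its new weight is at least $\rho_{\ell(e)}/2\ge\sigma(C)$. Both arcs of type~4 have new weight $\rho_{\ell(Q)}/2\ge\sigma(C)$.

For type~3, let $Q$ be the owner and $\ell=\ell(Q)$. By (P3), the node $C$ is the parent of $Q^-$ and $Q^+$, and has level $\ell$. Consider first $u^-\to v^-$, where $\varphi(u^-)=\rho_\ell/2$. If $v$ is in no satellite, or in one of level less than $\ell$, then $\varphi(v^-)\le\rho_\ell/4$, and the new weight is at least $\rho_\ell/4=\sigma(C)$. Otherwise $v$ lies in a satellite of level exactly $\ell$. The weight is then unchanged, and by (P3) the head lies in a leaf child of $C$ that comes after $Q^-$. Now consider $v^+\to u^+$, whose weight is unchanged. Its head lies in the leaf $Q^+$. Its tail lies in an internal child, in a leaf that is not a copy of a satellite, or in the $+$ copy of a satellite that comes after $Q$. Each of these precedes $Q^+$.

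Finally we verify (G4). A skeleton edge inside a leaf has arcs in both directions, of weight at most $16\sigma(C)$ by (P2). An edge $v^-v^+$ has arcs of weight $2\sigma(C)$ in both directions. For an edge $u^+v^+$ of level $\ell$, the node $C$ has level $\ell$, and reweighting does not affect the distances between $u^+$ and $v^+$. Either vertex is reached from the other by an arc of the edge $uv$, at most one arc from a $+$ copy to a $-$ copy, and at most one arc of weight zero. By (P1), this costs at most $5\rho_\ell=20\sigma(C)$.
\end{proof}

\section{Algorithm for the Guided Problem}\label{sec:guided}

By Theorem~\ref{thm:reduce}, it remains to prove the following.

\begin{theorem}\label{thm:guided}
Given a directed graph with $O(n)$ vertices and $O(m)$ arcs, a guide, and a source $s$, we can compute a shortest-path tree in $O(m\log\log n)$ time.
\end{theorem}

\begin{proof}
Write $\delta(v)$ for the distance from $s$ to $v$. It is finite by (G4). Give each skeleton edge the length $20\sigma(C)$, where $C$ is the lowest internal node containing its ends. By (G4),
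\begin{equation}\label{eq:lip}
|\delta(u)-\delta(v)|\ \le\ \dist_S(u,v)\qquad\text{for all }u,v.
\end{equation}
Let $\mass(X)$ be the total length of the skeleton edges inside a node $X$. The values of $\delta$ on $X$ then span an interval of length at most $\mass(X)$. By (G2), each skeleton edge contributes at most $20(1+\frac12+\frac14+\cdots)$ to the following sum over internal nodes, so
\begin{equation}\label{eq:mass}
\sum_C \frac{\mass(C)}{\sigma(C)}\ =\ O(n).
\end{equation}

\paragraph{Grouping the children.}
We cannot afford a separate heap deletion for each child of a node with many children. So we divide the children of each internal node $C$ into groups. Choose a vertex in each child, and list the children as $X_1,\ldots,X_h$ so that the chosen vertices $x_1,\ldots,x_h$ follow a fixed depth-first order of $S$. This list is used only for grouping. Lay out on a line, from left to right, an interval of length $\mass(X_i)$ for each $X_i$, with a gap of $\dist_S(x_i,x_{i+1})$ between consecutive intervals. The gaps sum to at most $2\mass(C)$, so the total extent is at most $3\mass(C)$.

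Form the groups greedily. Begin a group with the next child, and add further children as long as the extent of the group is at most $k\sigma(C)$. This has three consequences.
\begin{enumerate}
\item[(i)] A group has at most $k+1$ children, since every gap is at least $\sigma(C)$.
\item[(ii)] In a group with more than one child, all values of $\delta$ are within $k\sigma(C)$ of each other, by~\eqref{eq:lip}.
\item[(iii)] The number $g(C)$ of groups satisfies $g(C)-1\le6\mass(C)/(k\sigma(C))$. Indeed, each group but the last, together with the next child, has extent more than $k\sigma(C)$, and these stretches cover each point at most twice.
\end{enumerate}
All groups can be computed in $O(n\log\log n)$ time.

\paragraph{The algorithm.}
Each vertex has a \emph{label}, initially $0$ for $s$ and $\infty$ otherwise. To \emph{scan} a vertex is to relax its outgoing arcs and update parent pointers in the usual way. Labels never fall below $\delta$. A node is \emph{finished} when all its vertices have been scanned.

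Nodes are \emph{opened} from the top down. The \emph{key} of an unopened node is the smallest label in it. On opening a leaf, we put its vertices in a heap ordered by label. On opening an internal node $C$, we set its \emph{clock} $t(C)$ to its key, and put the children in each group in a heap ordered by key. The groups are initially \emph{asleep}. The sleeping groups of $C$ are kept in another heap, ordered by their smallest keys.

The procedure $\Advance(X,\tau)$ applies to an open node $X$. If $X$ is a leaf, it removes and scans the vertex of smallest label, as long as that label is less than $\tau$. If $X$ is an internal node $C$, it repeats the following \emph{step} as long as $C$ is unfinished and $t(C)<\tau$. Put $t=t(C)$ and $t'=t+\sigma(C)/2$.
\begin{enumerate}
\item Wake every sleeping group whose smallest key is less than $t'$.
\item Form an \emph{agenda}. It consists of the open unfinished children of $C$, and all children with key less than $t'$ in the heaps of awake groups. The latter are removed from those heaps. Groups with empty heaps are discarded.
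\item While the agenda is nonempty, remove the child $Y$ that comes first in the order of the guide. Open $Y$ if necessary, and call $\Advance(Y,t')$. If a relaxation during this loop lowers below $t'$ the key of a child that is still in a group heap, move that child to the agenda, and wake its group if it is asleep.
\item Set $t(C)=t'$.
\end{enumerate}
To run the algorithm, open the root and call $\Advance$ on it with $\tau=\infty$.

\paragraph{Correctness.}
Fix a shortest-path tree from $s$. Call a node $X$ \emph{ready for $\tau$} if the following holds: for every tree arc $u\to v$ with $u\notin X$, $v\in X$, and $\delta(v)<\tau$, the vertex $u$ has been scanned. Put $\sigma(X)=0$ for leaves. We prove, by induction along the execution, that:
\begin{itemize}
\item every vertex has label $\delta(v)$ when it is scanned;
\item whenever $\Advance(X,\tau)$ is called, $X$ is ready for $\tau+\sigma(X)$;
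\item when that call returns, every $v\in X$ with $\delta(v)<\tau$ has been scanned.
\end{itemize}
The root is ready for every $\tau$. We use the following form of Dijkstra's argument.
\begin{quote}
$(*)$ If $X$ is ready for $\tau$ and has an unscanned vertex with $\delta<\tau$, then the smallest label of an unscanned vertex of $X$ equals the smallest value of $\delta$ on such vertices.
\end{quote}
To see this, take an unscanned $v\in X$ with smallest $\delta$. Consider the maximal final segment, inside $X$, of the tree path to $v$. The first unscanned vertex on that segment is $s$ or has a scanned tree parent. Its label is therefore correct, and is at most $\delta(v)$.

Statement $(*)$ proves the assertions for a call on a leaf. For an internal node $C$, we maintain that all its vertices with $\delta<t(C)$ have been scanned. This holds when the root is opened. Any other node is opened when its key is below a threshold for which it is ready, so by $(*)$ its clock starts at its smallest value of $\delta$.

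Consider a step of $\Advance(C,\tau)$, so that $t<\tau$. Every vertex scanned during the step has label at least $t$. An arc of weight at least $\sigma(C)$ therefore cannot add a child to the agenda. By (G3), additions always come later in the order than the child being processed. So we may regard the children as taking their turns in order, with those not on the agenda doing nothing.

We claim that each child $Y$ is ready for $t'+\sigma(Y)$ at its turn, and that after its turn all its vertices with $\delta<t'$ have been scanned. Let $u\to v$ be a tree arc entering $Y$ with $\delta(v)<t'+\sigma(Y)$. By (G2), we have $\delta(v)<t+\sigma(C)$. There are three cases.
\begin{itemize}
\item If $u\notin C$, then $u$ has been scanned, because $C$ is ready for $\tau+\sigma(C)$.
\item If $u\in C$ and the arc weighs at least $\sigma(C)$, then $\delta(u)<t$, so $u$ was scanned before this step.
\item Otherwise, by (G3), $Y$ is a leaf and $u$ lies in an earlier child. Then $\delta(u)\le\delta(v)<t'$, so $u$ was scanned by the end of that child's turn.
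\end{itemize}
Thus $Y$ is ready. If it has an unscanned vertex with $\delta<t'$, then either it is open, or its key is less than $t'$ by $(*)$. In both cases it is on the agenda, and the call $\Advance(Y,t')$ scans all such vertices. This proves the claim, and restores the invariant for the new clock value $t'$. When the call on $C$ returns, either $C$ is finished or $t(C)\ge\tau$, as required.

\paragraph{Running time analysis.}
Number the vertices so that every node is an interval. Store the labels in a split-findmin structure, and split the interval of an internal node into those of its children when it is opened. An integer set holding the splitting points identifies the highest unopened node containing a given vertex. A relaxation then updates either the heap of an open leaf, or the key of this one node together with the two heaps and the agenda of its parent. Each agenda is an integer set of positions among the children. By Lemma~\ref{lem:tools}, all relaxations and openings take $O(m\log\log n)$ time. Deletions from leaf heaps and group heaps take $O(n\log k)$ time, by (G1) and~(i).

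Now fix an internal node $C$, and write $\beta(C)=\mass(C)/\sigma(C)$. Its clock starts at its smallest value of $\delta$, and it is finished once the clock passes the largest. So it makes at most $2\beta(C)+1$ steps. Similarly, a child $Y$ is on the agenda in at most $2\mass(Y)/\sigma(C)+2$ steps. The masses of the children sum to at most $\mass(C)$. By~\eqref{eq:mass}, there are $O(n)$ steps and agenda operations in the entire algorithm, each taking $O(\log\log n)$ time.

Each step also inspects every awake group. By (ii), a group is empty $O(k)$ steps after it wakes. Charge the inspections of one group of $C$ to the steps of $C$. By (iii), the other groups are inspected $O(k(g(C)-1))=O(\beta(C))$ times. This is again $O(n)$ in total.

Finally, deleting the groups from the heap of sleeping groups costs $O(1)$ if $g(C)=1$, and $O((g(C)-1)\log n)$ otherwise. By (iii) and~\eqref{eq:mass}, the total is $O(n+(n/k)\log n)=O(n)$.
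\end{proof}

Theorems~\ref{thm:reduce} and~\ref{thm:guided} together give the main result.

\begin{theorem}
Single-source shortest paths in a connected undirected graph with $n$ vertices, $m$ edges, and nonnegative real weights can be computed deterministically in $O(m\log\log n)$ time, using only additions and comparisons on the weights.
\end{theorem}

\section{Final Remarks}

The algorithm does not sort the vertices by distance, nor even by the order of magnitude of their distances. In a star with widely separated weights, centered at the source, almost every outer vertex becomes a satellite by itself. These satellites all receive the top level, and their relative order is never determined.

Undirectedness is used in two places. It lets a path between two neighbors of a satellite be replaced by a path in the minimum spanning tree, which gives (P4). It also gives the two-sided bound~\eqref{eq:lip}, which limits how long a node or a group stays active. We do not see a substitute for either in directed graphs.

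We have not reached linear time. The factor $\log\log n$ arises in the finger searches, in the heaps of logarithmic size, and in the integer sets. It would be interesting to obtain $O(m+n\log\log n)$ time, and to decide whether constructing a shortest-path tree in an undirected graph is asymptotically as easy as verifying one.

\end{document}
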